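\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\kgot}{\mathfrak{k}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\clif}{\mathbf{c}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}

\title{Formal geometric quantization and $L^2$ harmonic spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a non-compact Hamiltonian manifold with proper moment map, quantization is
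known to commute with reduction once the Dirac operator has been deformed by
the moment map. We remove the deformation. Suppose that the metric is complete
and has bounded sectional curvature. Beyond a tensor power which depends only
on the dimension and on the curvature bound, the $L^2$-kernel of the Dirac
operator with half-form correction has finite multiplicities and is equal to
the formal geometric quantization. No growth condition is imposed on the
action.
\end{abstract}

\maketitle

{\small\tableofcontents}

In \cite{P11}, Paradan shows that two quantizations of a Hamiltonian
$K$-manifold with proper moment map agree. This gives a second proof of the
theorem of Ma and Zhang \cite{MZ}, which settled a conjecture of Vergne
\cite{V}. One quantization is assembled from the reduced spaces. The other is
an index localized by the moment map.

Both are built from the group action. The Hilbert space that geometric
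quantization prescribes is a third object: the space of square-integrable
solutions of the Dirac equation, which is defined before any group is chosen.

We prove that, for manifolds of bounded curvature and for small Planck
constant, this Hilbert space is equal to the other two quantizations.

\section{Introduction and statement of results}

Let $K$ be a compact connected Lie group with Lie algebra $\kgot$, and let
$V_\mu$, $\mu\in\widehat K$, be its irreducible representations. Let
$(M,\Omega,\Phi)$ be a connected Hamiltonian $K$-manifold of dimension $2n$. We
keep the signs of \cite{P11}. For $\xi\in\kgot$ we put
$X_\xi(x)=\frac{d}{dt}e^{-t\xi}x|_{0}$ and $\Phi_\xi=\langle\Phi,\xi\rangle$,
so that
\begin{equation}\label{eq:moment}
\iota(X_\xi)\Omega=-d\Phi_\xi .
\end{equation}
Fix an invariant compatible almost complex structure $J$, and let
$g=\Omega(\cdot,J\cdot)$. There are two usual choices of a spinor bundle.

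$\bullet$ $M$ is \emph{prequantized} if it carries an equivariant
Kostant--Souriau line bundle $L$. One takes $S_L=\wedge_\C TM\otimes L$.

$\bullet$ $M$ is \emph{spin-prequantized} if it carries an equivariant
spin$^c$ spinor bundle $S$ whose determinant line bundle prequantizes
$(2\Omega,2\Phi)$. This is the half-form correction of the first choice. It is
the one that produces the discrete series \cite{AS,P03}.

In both cases the Levi-Civita connection and the connection on the determinant
bundle define a Dirac operator $D$.

\begin{defi}
When $g$ is complete, $\Hcal(M,S)$ denotes the kernel of $D$ in $L^2(M,S)$. It
is a unitary representation of $K$.
\end{defi}

Suppose that $\Phi$ is proper. Pushing the symbol of $D$ along the Kirwan
vector field gives a virtual representation $\Qcal^\Phi_K(M,S)$ with finite
multiplicities (see Section \ref{sec:QPhi}). The theorem of Meinrenken and
Meinrenken--Sjamaar \cite{M,MS}, and its spin$^c$ version by Paradan--Vergne
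\cite{PV}, extend to it.

\begin{theo}\label{theo:known}
Assume that $\Phi$ is proper.

{\rm (a) (\cite{MZ,P11})} If $M$ is prequantized, $\Qcal^\Phi_K(M,S_L)$ is
equal to the formal quantization
$\Qcal^{-\infty}_K(M,L)=\sum_\mu\Qcal(M_\mu)V_\mu$ of \cite{W,P09}. Here
$\Qcal(M_\mu)$ is the Riemann--Roch number of $M_\mu=\Phi^{-1}(K\mu)/K$.

{\rm (b) (\cite{HS})} If $M$ is spin-prequantized, each multiplicity of
$\Qcal^\Phi_K(M,S)$ is a finite sum of spin$^c$ indices of reduced spaces. When
the generic infinitesimal stabilizer is abelian, the multiplicity of $V_\mu$ is
the spin$^c$ index $\Qcal^{\rm spin}(M_{\mu+\rho})$, where $\rho$ is half the
sum of the positive roots.
\end{theo}

Theorem \ref{theo:known} says nothing about $\Hcal(M,S)$, not even that its
multiplicities are finite. Here is our main result.

\begin{theo}\label{theo:main}
For every $n$ there is $\delta_n>0$ with the following property. Let $M$ be a
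spin-prequantized Hamiltonian $K$-manifold of dimension $2n$ with proper moment
map. Suppose that $g$ is complete and that its sectional curvature satisfies
$|\sec|\le\delta_n$. Then $\Hcal(M,S)$ consists of even spinors, it has finite
$K$-multiplicities, and
$$
\Hcal(M,S)=\Qcal^\Phi_K(M,S).
$$
In particular, if the generic infinitesimal stabilizer is abelian, then
$$
\dim\hom_K\big(V_\mu,\Hcal(M,S)\big)=\Qcal^{\rm spin}(M_{\mu+\rho})
\quad\text{for all }\mu\in\widehat K .
$$
\end{theo}

Replacing $\Omega$ by $k\Omega$ divides the curvature by $k$. So if
$|\sec|\le B$, the theorem applies to every spin-prequantized multiple
$k\Omega$ with $k\ge B/\delta_n$. This threshold is independent of the group,
of the action and of $\mu$. Nothing is assumed about the injectivity radius,
the critical set of $|\Phi|^2$, the singularities of the reduced spaces, or the
growth of the fields $X_\xi$. Without a curvature bound the statement can fail
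for all $k$, already on the cotangent bundle of a circle.

For the uncorrected bundle we have the following version, where
$\Delta=\dv\operatorname{grad}$.

\begin{theo}\label{theo:RR}
For every $n$ there is $c_n>0$ with the following property. Let $M$ be a
prequantized Hamiltonian $K$-manifold of dimension $2n$ with proper moment map,
with $g$ complete and $|\sec|\le B$. Let $k\ge c_nB$ be a positive integer.
Assume either that
\begin{enumerate}
\item[(i)] the map $k\Phi-\frac14\Delta\Phi$ is proper, or that
\item[(ii)] some component $\Phi_\xi$ is proper.
\end{enumerate}
Then $\Hcal(M,S_{L^k})$ consists of even spinors and is equal to
$\Qcal^{-\infty}_K(M,L^k)$.
\end{theo}

Condition (ii) always holds for a circle action. Condition (i) holds for large
$k$ if $|\Delta\Phi|=O(1+|\Phi|)$. We do not know whether these conditions can
be dropped from Theorem \ref{theo:RR}.

The general quantization theorems for proper moment maps
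\cite{MZ,P11,HS} use a deformation or a boundary condition made from $\Phi$. So
does the extension to non-compact groups in \cite{HM}. The undeformed kernel
was understood in cases where it can be computed, such as Hermitian vector
spaces \cite{P09}, the cotangent bundle of $K$ \cite{Hall} and the orbits of
the discrete series \cite{AS,P03}. Loizides and Song \cite{LS} obtained finite
multiplicities for an undeformed operator attached to a loop group space. There
the generating vector fields are bounded. We know of no earlier general theorem
on the multiplicities of $\Hcal(M,S)$.

The difficulty is that properness gives no evident control of $X_\xi$ and
$\nabla X_\xi$ in terms of $\Phi$, so that it is not clear whether the usual
deformation is a path of Fredholm operators. We use a different path.

\begin{enumerate}
\item[$\bullet$] In Section \ref{sec:convex} we prove a local convexity
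property of moment maps which is uniform over all compact groups. Where $\Phi$
is large, some component $\Phi_\xi$ has an almost non-negative Taylor
polynomial of order two. As in the Zassenhaus--Margulis lemma, the point is
that a limiting Lie algebra is nilpotent.
\item[$\bullet$] In Section \ref{sec:estimate} we show that the deformation in
these directions is invertible at infinity for all values of its parameter. The
zero-point energy absorbs the errors, in the spirit of Melin's inequality
\cite{Melin}.
\item[$\bullet$] In Section \ref{sec:witten} we prove an estimate of the type
of Tian--Zhang \cite{TZ} for arbitrary equivariant maps. It connects our
deformation with the usual one.
\end{enumerate}

We also use Braverman's index theorem \cite{Br}, the vanishing argument of
\cite{BU,MM}, and the relative index technique of Gromov--Lawson \cite{GL}.
Section \ref{sec:other} contains the proof of Theorem \ref{theo:RR} and some
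consequences. Section \ref{sec:example} treats the cotangent bundle of a
circle.

\section{Dirac operators on non-compact manifolds}

We identify $\kgot^*$ with $\kgot$ by an invariant scalar product, scaled so
that
\begin{equation}\label{eq:norm}
|[\xi,\zeta]|\le|\xi|\,|\zeta| .
\end{equation}
Let $c_\mu^2$, with $c_\mu\ge0$, be the eigenvalue of the Casimir operator on
$V_\mu$, and put $R_\mu=n+c_\mu$. Unless we say otherwise, the constants $C$
and those implied by $O(\cdot)$ depend only on $n\ge1$.

\subsection{The setting}

To treat both spinor bundles together, we let $\Omega$ be only approximately
compatible with the metric.

\begin{defi}
Let $0<\delta\le1$. A \emph{$\delta$-flat $K$-manifold} is a connected complete
Riemannian manifold $(M,g)$ of dimension $2n$ with an isometric $K$-action, an
invariant orthogonal almost complex structure $J$, an invariant closed $2$-form
$\Omega$ and an equivariant map $\Phi$ satisfying \eqref{eq:moment}, such that
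$$
|\Rm|\le\delta,\qquad|\nabla J|\le\delta,\qquad
|\Omega-g(J\cdot,\cdot)|\le\delta .
$$
\end{defi}

Let $A_\xi=\nabla X_\xi$, a skew endomorphism of $TM$. Let $(e_j)$ be a local
orthonormal frame, and let $\clif$ be Clifford multiplication, with
$\clif(v)^2=-|v|^2$. For an endomorphism $G$ of $TM$ we put
$\gamma(G)=\frac14\sum_j\clif(e_j)\clif(Ge_j)$. The singular value
decomposition of $G$ gives
\begin{equation}\label{eq:trace}
\|\gamma(G)\|\le\tfrac14\|G\|_1,
\end{equation}
where $\|\cdot\|_1$ is the trace norm.

A \emph{spinor bundle} on a $\delta$-flat $K$-manifold is an equivariant bundle
$S$ of irreducible Clifford modules, with an invariant unitary Clifford
connection. Its curvature and the infinitesimal action on its sections are
required to be
\begin{equation}\label{eq:kostant}
R^S=\gamma(\Rm)-i\Omega,\qquad
\Lcal(\xi)=\nabla_{X_\xi}-\gamma(A_\xi)+i\Phi_\xi .
\end{equation}
This says that $\det S$ prequantizes $(2\Omega,2\Phi)$. The endomorphism
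$N=\frac n2-i\gamma(J)$ has eigenvalues $0,\dots,n$, and its parity is the
grading $S=S^+\oplus S^-$.

Write $\nabla=\nabla'+\nabla''$, with
$\nabla''_v=\frac12(\nabla_v+i\nabla_{Jv})$. If $P$ is a symmetric endomorphism
of $TM$ that commutes with $J$, we put
$P[\nabla's]=\sum_j\re\langle\nabla'_{Pe_j}s,\nabla'_{e_j}s\rangle$, and
likewise for $\nabla''$.

\begin{lem}
For $s\in C_c^\infty(M,S)$ and $\delta$ small enough,
\begin{gather}
\Big|\int P[\nabla's]-P[\nabla''s]-\tfrac12\tr P\,|s|^2\Big|
\le C\int(\delta|P|+|\nabla P|)(|s|+|\nabla s|)|s|,\label{eq:parts}\\
\|Ds\|^2\ge(2-C\delta)\|\nabla''s\|^2+2\langle Ns,s\rangle-C\delta\|s\|^2 .
\label{eq:gap}
\end{gather}
In particular $\Hcal(M,S)$ consists of even spinors.
\end{lem}

\begin{proof}
The matrix $\beta_{jl}=g(JPe_j,e_l)$ is skew, and
$$
P[\nabla's]-P[\nabla''s]
=-\sum\beta_{jl}\re\langle i\nabla_{e_l}s,\nabla_{e_j}s\rangle .
$$
Integration by parts turns this into a term containing $\nabla\beta$, plus
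$$
\tfrac12\sum\beta_{jl}\langle iR^S(e_j,e_l)s,s\rangle
=\big(\tfrac12\tr P+O(\delta|P|)\big)|s|^2 .
$$
This proves \eqref{eq:parts}. For $P=1$ it gives
$\|\nabla s\|^2\ge(2-C\delta)\|\nabla''s\|^2+(n-C\delta)\|s\|^2$. The
Lichnerowicz formula reads $D^2=\nabla^*\nabla+2N-n+O(\delta)$, so
\eqref{eq:gap} follows. Finally $N\ge1$ on $S^-$, and $C_c^\infty$ is a core
for $D$ because $g$ is complete.
\end{proof}

\subsection{Deformed operators and the character $\Qcal^\Phi$}\label{sec:QPhi}

In this subsection $M$ is any even-dimensional Riemannian spin$^c$
$K$-manifold, and $\Phi$ is defined by \eqref{eq:kostant}. Let
$\eta:M\to\kgot$ be smooth and equivariant. We put $v(x)=X_{\eta(x)}(x)$, and
we define $\Phi_\eta$, $A_\eta$ and $\Lcal(\eta)$ pointwise in the same way.
Thus
\begin{equation}\label{eq:dv}
\nabla_ev=A_\eta e+X_{d\eta(e)} .
\end{equation}
The deformed operator is $D_\eta=D-i\clif(v)$. It is essentially self-adjoint
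when $M$ is complete. Since $D\clif(v)+\clif(v)D=4\gamma(\nabla v)-2\nabla_v$,
formula \eqref{eq:kostant} gives
$$
D_\eta^2=D^2+|v|^2+2\Phi_\eta+2i\gamma(A_\eta)-4i\gamma(\nabla v)
+2i\Lcal(\eta).
$$

A \emph{$\mu$-section} will mean a compactly supported smooth section in the
$V_\mu$-isotypic component. Let $s$ be one, and let $(\xi_j)$ be an orthonormal
basis of $\kgot$. The function $|\eta|$ is invariant, so
$\int|\eta|\sum_j|\Lcal(\xi_j)s|^2=c_\mu^2\int|\eta||s|^2$. By the
Cauchy--Schwarz inequality,
\begin{multline}\label{eq:bochner}
\|D_\eta s\|^2\ge\|Ds\|^2+\int\big(|v|^2+2\Phi_\eta-2c_\mu|\eta|\big)|s|^2\\
+\re\int\big\langle(2i\gamma(A_\eta)-4i\gamma(\nabla v))s,s\big\rangle .
\end{multline}

If $\varphi,\psi$ are real functions with $\varphi^2+\psi^2=1$, then
\begin{equation}\label{eq:IMS}
\|D_\eta(\varphi s)\|^2+\|D_\eta(\psi s)\|^2
=\|D_\eta s\|^2+\int(|d\varphi|^2+|d\psi|^2)|s|^2 .
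\end{equation}
Suppose that $M$ is complete, and that $\|D_\eta s\|\ge c\|s\|$, with $c>0$,
for the $\mu$-sections supported outside some compact set. By \eqref{eq:IMS}
and Rellich's lemma, $D_\eta$ is then Fredholm on the $V_\mu$-isotypic
component. We write $\ind_\mu D_\eta$ for the multiplicity of $V_\mu$ in
$\ker D_\eta^+-\ker D_\eta^-$.

Let $U$ be a relatively compact invariant open set such that $v$ has no zero on
$\partial U$. The symbol $(x,p)\mapsto\clif(p-v(x))$ is transversally elliptic
on $U$. We denote its index \cite{A} by $\Qcal^\eta_K(U,S)$. If $\Psi$ is a
proper moment map for a closed $2$-form, its vector field has no zero on a
regular level of $|\Psi|^2$. One defines, as in \cite{P11},
$$
\Qcal^\Psi_K(M,S)=\lim_{r\to\infty}\Qcal^\Psi_K(\{|\Psi|^2<r\},S),
$$
where $r$ runs over the regular values.

We need the following case of \cite[Theorems 2.9 and 5.5]{Br}. Suppose that
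$\partial U$ is smooth, and let
$\widehat U=\overline U\cup(\partial U\times[0,\infty))$. Using a collar,
extend the metric, $S$, its connection and $\eta$ to $\widehat U$, so that they
are of product type at infinity and $v$ has no zero outside $U$. Let $h\ge1$ be
a smooth invariant function, equal to $1$ on $U$ and to the cylinder coordinate
at infinity.

\begin{theo}[Braverman]\label{theo:Br}
For $T>0$ the $L^2$-kernel of $D_{Th\eta}$ on $\widehat U$ has finite
multiplicities, and the index of $D_{Th\eta}$ is $\Qcal^\eta_K(U,S)$.
\end{theo}

\subsection{Taylor polynomials of the moment map}

Let $M$ be $\delta$-flat. For $\xi\in\kgot$ we put
$$
u_\xi=-JX_\xi,\qquad W_\xi=-\tfrac12(JA_\xi+A_\xi J),\qquad
\sigma_\xi=\tfrac12\tr W_\xi .
$$
The endomorphism $W_\xi$ is symmetric and commutes with $J$. The functions
$\sigma_\xi$ are the components of an equivariant map $\sigma:M\to\kgot^*$, and
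$|\sigma_\xi|\le\frac12\|A_\xi\|_1$. We consider the polynomial
$$
q_{x,\xi}(y)=\Phi_\xi(x)+g(u_\xi,y)+\tfrac12g(W_\xi y,y),\qquad y\in T_xM .
$$
Its mean for the standard Gaussian measure is
$$
\tau_x(\xi)=\Phi_\xi(x)+\sigma_\xi(x).
$$
Fix a rotation-invariant Euclidean norm $|q|$ on the polynomials of degree at
most $2$. On non-negative polynomials this norm is comparable to the Gaussian
mean.

The field $X_\xi$ preserves $J$, so $[A_\xi,J]=\nabla_{X_\xi}J$. It is a
Killing field, so $\nabla A_\xi$ is a contraction of $\Rm$ with $X_\xi$. Hence,
with errors $O(\delta|q_{x,\xi}|)$,
\begin{equation}\label{eq:jet}
A_\xi\approx JW_\xi,\qquad d\Phi_\xi\approx g(u_\xi,\cdot),\qquad
\nabla u_\xi\approx W_\xi,\qquad\nabla W_\xi\approx0 .
\end{equation}
Identify the tangent spaces along $t\mapsto\exp_x(tz)$ by parallel transport.
Gronwall's lemma then gives
\begin{equation}\label{eq:transport}
\big|q_{\exp_xz,\xi}-q_{x,\xi}(z+\cdot)\big|
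\le C(\Lambda)\,\delta\,|q_{x,\xi}|\qquad\text{for }|z|\le\Lambda ,
\end{equation}
where $C(\Lambda)$ depends only on $n$ and $\Lambda$.

\section{Proof of Theorem \ref{theo:main}}

We prove a more precise statement, in which $\Phi$ need not be proper.

\begin{theo}\label{theo:precise}
There are $\delta>0$ and $\ell\ge1$, depending only on $n$, with the following
property. Let $S$ be a spinor bundle on a $\delta$-flat $K$-manifold $M$. Let
$\mu\in\widehat K$, and suppose that $\{|\Phi|\le\ell R_\mu\}$ is compact. Let
$\Psi=\Phi+a_0\sigma$, where $a_0\in[0,\frac12]$. Then:

$\bullet$ $V_\mu$ has finite multiplicity in $\Hcal(M,S)$, and the set
$Y=\{|\Psi|\le R_\mu\}$ is compact.

$\bullet$ Let $U\supset Y$ be a relatively compact invariant open set with
smooth boundary, on which boundary the vector field of $\Psi$ has no zero. Then
$V_\mu$ has the same multiplicity in $\Hcal(M,S)$ and in $\Qcal^\Psi_K(U,S)$.
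\end{theo}

Let us see why Theorem \ref{theo:main} follows. A symplectic form is harmonic
and has constant length for a compatible metric. The Weitzenb\"ock formula
therefore gives the pointwise bound
\begin{equation}\label{eq:nablaJ}
|\nabla J|^2\le C|\Rm| .
\end{equation}
So $M$ is $\delta$-flat if $\delta_n$ is small. We apply Theorem
\ref{theo:precise} with $a_0=0$ and $U=\{|\Phi|^2<r\}$, and let $r\to\infty$.

Theorem \ref{theo:precise} rests on three propositions.

\begin{defi}\label{def:positive}
A smooth map $\xi:M\to\kgot$ is \emph{$\eps$-positive} at $x$ if
$\tau:=\tau_x(\xi(x))>0$ and
\begin{enumerate}
\item[(a)] $q_{x,\xi(x)}(y)\ge-\eps\tau(1+|y|^2)$ for all $y\in T_xM$;
\item[(b)] $|q_{x,d\xi(e)}|\le\eps\tau$ for all unit vectors $e\in T_xM$;
\item[(c)] $R_\mu|\xi(x)|\le\eps\tau$.
\end{enumerate}
\end{defi}

These conditions define a convex cone. We always take $\eps<\frac13$. Then (a)
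implies $|q_{x,\xi(x)}|\le C\tau$.

The first proposition produces such maps.

\begin{prop}\label{prop:exist}
Given $\eps$, there are $\delta,\alpha>0$ and $\ell\ge1$, depending only on $n$
and $\eps$, with the following property. Let $M$ be $\delta$-flat, and let $Z$
be the closed $\ell$-neighborhood of $\{|\Phi|\le\ell R_\mu\}$. There is a
smooth equivariant map $\xi:M\to\kgot$ which is $\eps$-positive on
$M\setminus Z$, with $\alpha\le\tau\le\alpha^{-1}$ there. Moreover
\begin{equation}\label{eq:segment}
|\Phi+a\sigma|>R_\mu\quad\text{on }M\setminus Z,\text{ for all }a\in[0,1].
\end{equation}
\end{prop}

The second one is an estimate which is uniform in the size of $\xi$.

\begin{prop}\label{prop:estimate}
There are $\eps>0$ and $C_1$, depending only on $n$, with the following
property. Let $S$ be a spinor bundle on a $\delta$-flat $K$-manifold, with
$\delta\le\eps$. Let $\xi$ be equivariant, and $\eps$-positive on an open set
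containing the support of a $\mu$-section $s$. Then
$$
\|D_\xi s\|^2\ge\int\big(\tfrac18\tau-C_1\delta\big)|s|^2 .
$$
\end{prop}

The third one concerns large deformations. We say that $\eta$ is
\emph{coercive} on a closed invariant set $F$ if there is $c>0$ such that, for
all large $T$, we have $\|D_{T\eta}s\|^2\ge cT\|s\|^2$ for the $\mu$-sections
supported in $F$.

\begin{prop}\label{prop:witten}
In the setting of Section \ref{sec:QPhi}, let $F$ be compact and invariant.
Suppose that
$$
\Phi_\eta+\tfrac14\|A_\eta\|_1>R_\mu|\eta|
$$
at each zero of $v$ in $F$. Then $\eta$ is coercive on $F$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{theo:precise}]
Take $\eps$ from Proposition \ref{prop:estimate}, and then
$\delta,\alpha,\ell,Z,\xi$ from Proposition \ref{prop:exist}, with
$\delta\le\eps$. The set $Z$ is compact since $M$ is complete. By
\eqref{eq:segment} it contains $Y$.

\smallskip
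\textbf{First step: from $D$ to $D_{T\xi}$.}
Outside $Z$ the vector field of $\xi$ has length at most $b=C\alpha^{-1}$. Put
$t_1=\alpha/(64b^2)$, and decrease $\delta$ so that
$C_1\delta\le t_1\alpha/16$. These constants depend only on $n$. Let $s$ be a
$\mu$-section supported outside $Z$. Proposition \ref{prop:estimate}, applied
to $t\xi$, gives
\begin{equation}\label{eq:far}
\|D_{t\xi}s\|^2\ge\frac{t\alpha}{16}\|s\|^2\qquad\text{for }t\ge t_1 .
\end{equation}
In particular $\|D_{t_1\xi}s\|\ge2t_1b\|s\|$. Hence
$\|D_{t\xi}s\|\ge t_1b\|s\|$ for $0\le t\le t_1$.

So all the operators $D_{t\xi}$, $t\ge0$, are Fredholm on the $V_\mu$-isotypic
component. They differ from $D$ by a norm-continuous family of bounded
operators. Since $\ker D^-=0$, the multiplicity of $V_\mu$ in $\Hcal(M,S)$ is
finite, and it equals $\ind_\mu D_{T\xi}$ for all $T\ge0$.

\smallskip
\textbf{Second step: from $\xi$ to $\Psi$.}
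Choose smooth invariant functions $a:M\to[0,\frac12]$ and $\theta:M\to[0,1]$ as
follows. Near $Z\cup\overline U$ we require $a=a_0$ and $\theta=0$. We require
$a=\frac12$ on the support of $\theta$, and $\theta=1$ outside a compact set.
Put
$$
\eta=(1-\theta)(\Phi+a\sigma)+\theta\xi .
$$
Since $\eta=\xi$ outside a compact set, $\ind_\mu D_{T\eta}=\ind_\mu D_{T\xi}$.

Outside $Z$, condition (a) at $y=0$ and condition (c) give
$$
\langle\Phi+\tfrac12\sigma,\xi\rangle=\tfrac12(\tau+\Phi_\xi)
\ge\tfrac12(1-\eps)\tau>R_\mu|\xi| .
$$
Combining this with \eqref{eq:segment} and with the definition of $Y$, we get
$$
\Phi_\eta+\tfrac14\|A_\eta\|_1\ge\langle\Phi+a\sigma,\eta\rangle>R_\mu|\eta|
\qquad\text{on }M\setminus Y .
$$
We use Proposition \ref{prop:witten} on a large compact set and \eqref{eq:far}
at infinity, and we patch the two estimates by \eqref{eq:IMS} with invariant
cutoff functions. This shows that $\eta$ is coercive on every closed invariant
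subset of $M$ disjoint from $Y$.

\smallskip
\textbf{Third step: excision.}
Form $\widehat U$ as in Theorem \ref{theo:Br}, starting from $\Psi$. The map
$h\Psi$ is coercive on every closed invariant subset of $\widehat U$ disjoint
from $Y$. Indeed, Proposition \ref{prop:witten} applies on compact parts. On
the product end, \eqref{eq:bochner} gives a potential at least
$c'T^2h^2-c''Th$, with $c'>0$.

Let $D_1=D_{T\eta}$ on $M$ and $D_2=D_{Th\Psi}$ on $\widehat U$. They agree on
$U$. Choose smooth invariant functions with $\varphi^2+\psi^2=1$, such that
$\varphi=1$ near $Y$ and $\psi=1$ outside a compact subset of $U$. We view them
on both manifolds. For large $T$ and all $\mu$-sections $s$ we have
$\|D_j(\psi s)\|\ge\lambda\|\psi s\|$, with $\lambda=\sqrt{cT}$. Consider
$$
\mathbb D=\begin{pmatrix}D_1&\lambda\varphi\\ \lambda\varphi&-D_2\end{pmatrix}
\quad\text{on }L^2(M,S)\oplus L^2(\widehat U,S),
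$$
with the grading reversed on the second summand. This operator is odd, and its
off-diagonal part is relatively compact. So
$\ind_\mu\mathbb D=\ind_\mu D_1-\ind_\mu D_2$.

The diagonal entries of $\mathbb D^2$ are $D_j^2+\lambda^2\varphi^2$, and its
other entries are $\pm\lambda\clif(d\varphi)$. By \eqref{eq:IMS} we have
$\mathbb D^2\ge\lambda^2-C'\lambda-C'$ on $\mu$-sections, where $C'$ depends
only on $\varphi$ and $\psi$. Hence $\ind_\mu\mathbb D=0$ for large $T$. By
Theorem \ref{theo:Br}, $\ind_\mu D_2$ is the multiplicity of $V_\mu$ in
$\Qcal^\Psi_K(U,S)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exist}}\label{sec:convex}

We begin with the local convexity property.

\begin{lem}\label{lem:convex}
For every $\eps_0>0$ there is $\ell\ge1$, depending only on $n$ and $\eps_0$,
with the following property. Let $M$ be an $\ell^{-1}$-flat $K$-manifold, let
$R\ge1$, and suppose that $|\Phi|>\ell R$ on the ball $B(x,\ell)$. Then there
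is $\xi\in\kgot$ such that
$$
\tau_x(\xi)=1,\qquad q_{x,\xi}(y)\ge-\eps_0(1+|y|^2),\qquad R|\xi|\le\eps_0 .
$$
\end{lem}

\begin{proof}
Suppose that $(M_j,K_j,x_j,R_j)$ is a counterexample with $\ell=j$, for each
$j\ge1$. We pass to subsequences freely. Identify $T_{x_j}M_j$ unitarily with
$\C^n$.

By \eqref{eq:transport}, the kernel of $\xi\mapsto q_{x_j,\xi}$ consists of the
$\xi$ for which $X_\xi$ and $\Phi_\xi$ vanish identically. It is an ideal, and
$\Phi$ takes its values in the orthogonal ideal. We replace $\kgot_j$ by the
latter. Its dimension $d$ is then bounded, and we may assume that it is
constant.

Put $r_j=\sqrt j\,R_j$, and define a new Euclidean norm on $\kgot_j$ by
$$
\|\xi\|^2=|q_{x_j,\xi}|^2+r_j^2|\xi|_j^2 ,
$$
where $|\cdot|_j$ is the invariant norm. Identify $(\kgot_j,\|\cdot\|)$
isometrically with $\R^d$. For each $\xi\in\R^d$ we may assume that
$q_{x_j,\xi}\to q_\xi$ and $r_j|\xi|_j\to p(\xi)$. Then
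\begin{equation}\label{eq:limit}
|q_\xi|^2+p(\xi)^2=\|\xi\|^2 .
\end{equation}

\emph{The limiting vector fields commute.} Up to signs,
$\Phi_{[\xi,\zeta]}$ is $\Omega(X_\xi,X_\zeta)$, the vector $X_{[\xi,\zeta]}$
is $A_\zeta X_\xi-A_\xi X_\zeta$, and $A_{[\xi,\zeta]}$ is
$[A_\zeta,A_\xi]+O(j^{-1}|X_\xi||X_\zeta|)$. With \eqref{eq:norm} this gives
$\|[\xi,\zeta]\|\le C\|\xi\|\|\zeta\|$. So the brackets converge to a Lie
bracket on $\R^d$. By the same formulas and \eqref{eq:jet}, the limiting Lie
algebra acts on $\C^n$ by the affine vector fields
$$
J\operatorname{grad}q_\xi(y)=b_\xi+B_\xi y ,
$$
where $B_\xi$ is skew-Hermitian.

In $\kgot_j$ the eigenvalues of $\ad\xi$ have modulus at most
$|\xi|_j\le\|\xi\|/r_j$. In the limit, every $\ad\xi$ is therefore nilpotent.
As $\ad B_\xi$ is semisimple, the $B_\xi$ commute. Let $E$ be their common
kernel. The bracket of two of our vector fields is a constant field
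$b=B_\zeta b_\xi-B_\xi b_\zeta$, which is orthogonal to $E$. By nilpotence,
$b$ is killed by a power of each $B_{\xi'}$, so $b\in E$. Hence $b=0$.

\emph{The limiting moment map has convex image.} For generic $\xi$, the map
$B_\xi$ is invertible on $E^\perp$. The $E^\perp$-component of the
corresponding field has a unique zero in $E^\perp$. By commutativity, the
$E^\perp$-components of all the fields vanish there. We take this point as
origin, and diagonalize the $B_\xi$ in coordinates $z_1,\dots,z_m$ on
$E^\perp$. The map $q:\C^n\to(\R^d)^*$ with components $q_\xi$ is then the
composition of
$$
\pi(z,e)=(|z_1|^2,\dots,|z_m|^2,e)\in[0,\infty)^m\times E
$$
with an affine map. So $q(\C^n)$ is convex.

Choose linear maps $S_j:\R^d\to(\R^d)^*$ which send the closed unit ball
$\mathbb B$ onto $\{\nu:|\nu|_j\le r_j\}$. They are bounded, so we may assume
that $S_j\to S_\infty$. The support function of $S_\infty\mathbb B$ is $p$.
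Consider the convex set $\Gamma=q(\C^n)+S_\infty\mathbb B$.

\emph{Suppose that $0$ is an interior point of $\Gamma$.} The set $\Gamma$ is
the image of $[0,\infty)^m\times E\times\mathbb B$ under an affine map. This
map is then onto, and $0$ is the image of an interior point. The map $\pi$ is a
submersion where all $z_i\ne0$. So $(y,w)\mapsto q(y)+S_\infty w$ is a
submersion at some zero $(y_0,w_0)$ with $|w_0|<1$. By \eqref{eq:transport},
the maps $\Phi(\exp_{x_j}y)+S_jw$ converge to it locally uniformly. By the
invariance of the degree on a small transversal disc, they have a zero near
$(y_0,w_0)$ for large $j$. Thus $|\Phi|\le r_j\le jR_j$ at a point within a
bounded distance of $x_j$. This contradicts the hypothesis.

\emph{Suppose that $0$ is not an interior point of $\Gamma$.} Then some
$\xi\ne0$ is non-negative on $\Gamma$, that is, $q_\xi\ge p(\xi)$ on $\C^n$. By
\eqref{eq:limit}, $q_\xi$ is not zero. So its Gaussian mean is positive.
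Moreover $R_j|\xi|_j\le\|\xi\|/\sqrt j$. For large $j$, the element
$\xi/\tau_{x_j}(\xi)$ has the three required properties. This is again a
contradiction.
\end{proof}

We turn to Proposition \ref{prop:exist}. We will choose $\Lambda\ge1$ large in
terms of $\eps$, and $\eps_0<1$ small in terms of $\eps$ and $\Lambda$. Lemma
\ref{lem:convex} then provides $\ell$, and $\delta\le\ell^{-1}$ is chosen last.

Let $(x_i)$ be a maximal $\Lambda/2$-separated family in $M\setminus Z$. Let
$\xi_i$ be given by Lemma \ref{lem:convex} at $x_i$, with $R=R_\mu$. The balls
$B(x_i,\Lambda/2)$ cover $M\setminus Z$. If $\delta\Lambda^2\le1$, the
Bishop--Gromov inequality shows that a point lies in at most $C$ of the balls
$B(x_i,\Lambda)$.

The polynomial $q_{x_i,\xi_i}+\eps_0(1+|y|^2)$ is non-negative, and its norm is
comparable to $1$. A translation of length at most $\Lambda$ changes norms by a
factor at most $C\Lambda^2$. Let $x\in B(x_i,\Lambda)$. By
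\eqref{eq:transport}, $q_{x,\xi_i}$ differs from such a translate by at most
$C(\Lambda)(\eps_0+\delta)$. So, if $\eps_0$ and $\delta$ are small, the
constant map $\xi_i$ is $\eps$-positive at $x$, and
\begin{equation}\label{eq:taui}
C^{-1}\Lambda^{-2}\le\tau_x(\xi_i)\le C\Lambda^2 .
\end{equation}

Choose smooth functions $\theta_i:M\to[0,1]$, supported in $B(x_i,\Lambda)$ and
equal to $1$ on $B(x_i,\Lambda/2)$, with $|d\theta_i|\le3/\Lambda$. Put
$\xi=\sum_i\theta_i^9\xi_i$. On $M\setminus Z$ conditions (a) and (c) hold by
convexity, and $\tau=\sum_i\theta_i^9\tau_x(\xi_i)$ satisfies bounds of the
form \eqref{eq:taui}. For (b) we use the inequality
$\theta^8\le\Lambda^{1/2}\theta^9+\Lambda^{-4}$. It gives
$$
|q_{x,d\xi(e)}|\le C\Lambda^{-1}\sum_i\theta_i^8\,\tau_x(\xi_i)
\le C\Lambda^{-1/2}\tau+C\Lambda^{-3}\le C\Lambda^{-1/2}\tau .
$$
This is at most $\eps\tau$ if $\Lambda$ is large. All the conditions obtained
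are convex and $K$-invariant, so we can make $\xi$ equivariant by averaging
over $K$.

It remains to prove \eqref{eq:segment}, which is clear for $a=0$. For
$0<a\le1$, the data $(g/a,J,\Omega/a,\Phi/a)$ are again $\delta$-flat, and they
have the same map $\sigma$. Lemma \ref{lem:convex} applies to them at any
$x\notin Z$, with $R=R_\mu/a$. It gives $\zeta\in\kgot$ with
$\langle\Phi(x)+a\sigma(x),\zeta\rangle=a$ and $R_\mu|\zeta|\le\eps_0a<a$. Hence
$|\Phi(x)+a\sigma(x)|>R_\mu$. \qed

\subsection{Proof of Proposition \ref{prop:estimate}}\label{sec:estimate}

On the open set where $\xi$ is $\eps$-positive we consider the fields
$$
f=\Phi_\xi+\eps\tau,\qquad u=u_\xi,\qquad W=W_\xi+3\eps\tau,\qquad
w=\tfrac12\tr W .
$$
By (a) we have $W\ge\eps\tau$, and $f+g(u,y)+\frac12g(Wy,y)\ge0$ for all $y$.
Hence
\begin{equation}\label{eq:f}
2f\ge g(W^{-1}u,u)\ge0,\qquad f+w\ge\tau .
\end{equation}
By \eqref{eq:jet} and (b) we have $d\tau=O(\tau)$, and then
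$$
\nabla u=W+O(\eps\tau),\qquad\nabla W=O(\eps\tau).
$$
Moreover $v=Ju$, and both $A_\xi$ and $\nabla v$ are equal to
$JW+O(\eps\tau)$. By \eqref{eq:trace} we have $-2i\gamma(JW)\ge-w$. Put
$V=|u|^2+2f$. Then \eqref{eq:bochner}, \eqref{eq:gap} and (c) give
\begin{equation}\label{eq:one}
\|D_\xi s\|^2\ge\int(2-C\delta)|\nabla''s|^2+(V-w-C\eps\tau-C\delta)|s|^2 .
\end{equation}
The potential $V-w$ can be negative. We show that the kinetic term makes up for
this.

Define
$$
P=2W(1+2W)^{-1},\qquad p=\frac{\eps\tau}{1+\eps\tau},\qquad
\Ecal=(2-P)[\nabla''s]+P[\nabla's].
$$
We have $p\le P\le1$, so
\begin{equation}\label{eq:E}
\Ecal\ge|\nabla''s|^2\qquad\text{and}\qquad\Ecal\ge p|\nabla s|^2 .
\end{equation}
Since $\nabla P=2(1+2W)^{-1}(\nabla W)(1+2W)^{-1}$, we have $|\nabla P|\le Cp$.
Also $\delta|P|\le C\eps\min(1,\tau)\le Cp$. So \eqref{eq:parts} gives
\begin{equation}\label{eq:two}
\int2|\nabla''s|^2\ge\int\Ecal-\tfrac12\tr P\,|s|^2-Cp\,(|s|+|\nabla s|)|s| .
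\end{equation}

Next consider the vector field $G=(2-P)u$. The form $\nabla's$ is complex
linear, so $|\nabla'_Gs|^2\le\frac12g(P^{-1}G,G)\,P[\nabla's]$. The same
inequality holds for $\nabla''s$, with $2-P$ in place of $P$. Now
$$
\tfrac12\big(P^{-1}+(2-P)^{-1}\big)(2-P)^2=(2-P)P^{-1}=1+W^{-1}.
$$
Using \eqref{eq:f} we obtain
$$
\big|G(|s|^2)\big|\le\Ecal+g\big((1+W^{-1})u,u\big)|s|^2\le\Ecal+V|s|^2 .
$$
On the other hand $(2-P)W=W+\frac12P$, so that
$\dv G=2w+\frac12\tr P+O(\eps\tau+p|u|)$. Integration by parts gives
\begin{equation}\label{eq:three}
\int\Ecal+V|s|^2\ge\int\big(2w+\tfrac12\tr P-C\eps\tau-Cp|u|\big)|s|^2 .
\end{equation}

We insert \eqref{eq:two} in \eqref{eq:one}, and apply \eqref{eq:three} to seven
eighths of $\Ecal+V|s|^2$. Since $\tr P\le4w$, we have
$\frac78(2w+\frac12\tr P)-\frac12\tr P-w\ge\frac12w$. Since $p\le\eps\tau$, we
find
\begin{multline*}
\|D_\xi s\|^2\ge\int\tfrac18\Ecal-C\delta|\nabla''s|^2-Cp|\nabla s||s|\\
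+\int\big(\tfrac18|u|^2-Cp|u|+\tfrac14f+\tfrac12w-C\eps\tau-C\delta\big)|s|^2 .
\end{multline*}
For small $\delta$, the first integrand is at least $-Cp|s|^2$, by
\eqref{eq:E}. We also have $\frac18|u|^2-Cp|u|\ge-Cp^2\ge-C\eps\tau$. By
\eqref{eq:f} we conclude that
$$
\|D_\xi s\|^2\ge\int\big(\tfrac14\tau-C\eps\tau-C\delta\big)|s|^2 .
$$
It suffices to choose $\eps$ with $C\eps\le\frac18$. \qed

\subsection{Proof of Proposition \ref{prop:witten}}\label{sec:witten}

Here the constants may depend on all the data. Let $H$ be the Hermitian part of
$$
2\Phi_\eta-2c_\mu|\eta|+2i\gamma(A_\eta)-4i\gamma(\nabla v).
$$
We first show that $H+\|\nabla v\|_1>0$ at each zero $x\in F$ of $v$.

Write $T_xM=E_1\oplus E_2$, where $E_1$ is the spectral subspace of $A_\eta$
for the eigenvalues of modulus greater than $|\eta(x)|$, and $E_2=E_1^\perp$.
Accordingly $A_\eta=A_1\oplus A_2$, with $\|A_2\|_1\le2n|\eta|$.

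The element $\eta(x)$ fixes $x$. So the maps $d\eta:T_xM\to\kgot$ and
$\zeta\mapsto X_\zeta(x)$ intertwine $-A_\eta$ with $\ad\eta(x)$. By
\eqref{eq:norm}, the first map vanishes on $E_1$ and the second takes its
values in $E_2$. Then \eqref{eq:dv} shows that $\nabla v=A_1\oplus G$, where
$G$ is an endomorphism of $E_2$. Hence
$$
2i\gamma(A_\eta)-4i\gamma(\nabla v)=-2i\gamma(A_1)+2i\gamma(A_2)-4i\gamma(G).
$$
By \eqref{eq:trace} we get, at $x$,
\begin{align*}
H+\|\nabla v\|_1
&\ge2\Phi_\eta-2c_\mu|\eta|+\tfrac12\|A_1\|_1-\tfrac12\|A_2\|_1\\
&\ge2\Phi_\eta+\tfrac12\|A_\eta\|_1-2R_\mu|\eta|>0 .
\end{align*}

The trace norm is dual to the operator norm. With a partition of unity we can
therefore find a smooth endomorphism $Q$ of $TM$, with $\|Q\|<1$ everywhere,
such that $H+\tr(Q\nabla v)>0$ at the zeros of $v$ in $F$. At these points
$\tr(Q\nabla v)=\dv(Qv)$. Expanding
$\|\nabla s+Tg(Qv,\cdot)s\|^2\ge0$ gives
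$$
\|\nabla s\|^2\ge\int\big(T\dv(Qv)-T^2|Qv|^2\big)|s|^2 .
$$
By \eqref{eq:bochner} and the Lichnerowicz formula, the $\mu$-sections
supported in $F$ satisfy
$$
\|D_{T\eta}s\|^2\ge
T\int\big\langle\big(H+\dv(Qv)+T(|v|^2-|Qv|^2)\big)s,s\big\rangle-C\|s\|^2 .
$$
Since $F$ is compact, the endomorphism in the integral is uniformly positive
for large $T$. \qed

\section{Further properties of $\Hcal$}\label{sec:other}

\subsection{Proof of Theorem \ref{theo:RR}}

We have $\det S_{L^k}=L^{2k}\otimes\wedge^n_\C TM$. The bundle $(TM,J)$ carries
the canonical Hermitian connection $\widetilde\nabla=\nabla-\frac12J(\nabla J)$.
Its curvature is $O(|\Rm|+|\nabla J|^2)$, which is $O(B)$ by
\eqref{eq:nablaJ}. On $TM$ we have
$$
\Lcal(\xi)-\widetilde\nabla_{X_\xi}=-A_\xi+\tfrac12J[A_\xi,J]=-JW_\xi .
$$
So $-\sigma$ is the moment map of $\wedge^n_\C TM$, and
\begin{equation}\label{eq:dsigma}
|d\sigma_\xi|\le CB|X_\xi|=CB|d\Phi_\xi| .
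\end{equation}
Since $\Omega$ is coclosed, $\Delta\Phi_\xi=-\dv(JX_\xi)=2\sigma_\xi$. The map
which \eqref{eq:kostant} attaches to $S_{L^k}$ is therefore
$k\Phi-\frac12\sigma=k\Phi-\frac14\Delta\Phi$.

We replace $g$ by $kg$, which does not change the kernel of $D$. If $c_n$ is
large, $S_{L^k}$ is then a spinor bundle on a $\delta$-flat $K$-manifold. Under
hypothesis (i) we apply Theorem \ref{theo:precise} with $a_0=\frac12$, that is,
with $\Psi=k\Phi$. We get
$\Hcal(M,S_{L^k})=\Qcal_K^{k\Phi}(M,S_{L^k})$, and we conclude by Theorem
\ref{theo:known}(a).

It remains to see that (ii) implies (i). The proper function $\Phi_\xi$ is
Morse--Bott, with even indices. Consider its downward gradient flow. The points
that flow to a critical component of positive index form a countable union of
submanifolds of codimension at least $2$. Its complement $M'$ is dense and
connected.

Suppose that $\Phi_\xi$ has a component $F$ of local minima. The basin of $F$
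is open. So is the set of points that flow to another local minimum or pass
below the level of $F$. These two sets are disjoint and cover $M'$, so all of
$M'$ flows to $F$.

It follows, whether or not there is a local minimum, that every point of $M'$
with $\Phi_\xi>0$ flows down to a fixed compact set, namely
$\Phi_\xi^{-1}(0)\cup F$. We integrate \eqref{eq:dsigma} along the flow lines,
and argue in the same way for $-\xi$. By density,
$|\sigma_\xi|\le CB|\Phi_\xi|+\text{const}$ on $M$. So
$k\Phi_\xi-\frac12\sigma_\xi$ is proper if $c_n$ is large, and (i) follows.
\qed

\subsection{Positivity and restriction}

The space $\Hcal(M,S)$ is a true representation, and its definition does not
involve $K$. This has two immediate consequences.

\begin{coro}
Under the hypotheses of Theorem \ref{theo:main}, all the multiplicities of
$\Qcal^\Phi_K(M,S)$ are non-negative. Under those of Theorem \ref{theo:RR}, the
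Riemann--Roch numbers of all the reduced spaces of $(M,L^k)$ are non-negative.
\end{coro}

One value of $k$ works for all the reduced spaces at once, although we have no
bound on their curvature or on their singularities.

Next, let $K'\subset K$ be a closed connected subgroup whose moment map is
still proper. Theorem \ref{theo:main} identifies the formal quantizations for
$K$ and $K'$ with the same Hilbert space. In this setting, that explains the
restriction theorems of \cite{P09,P18}.

\subsection{Moment maps that are not proper}

For a torus, one only needs properness near the level under consideration.

\begin{coro}
Keep the hypotheses of Theorem \ref{theo:main}, except that $\Phi$ need not be
proper. Suppose that $K$ is a torus, and that $\Phi$ is proper over a
neighborhood of a weight $\mu$. Let $r>0$ be a small regular value of
$|\Phi-\mu|^2$. Then $\mu$ has finite multiplicity in $\Hcal(M,S)$, equal to
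its multiplicity in $\Qcal_K^{\Phi-\mu}(\{|\Phi-\mu|^2<r\},S)$.
\end{coro}

\begin{proof}
Twisting $S$ by a character, we may assume that $\mu=0$, so that $R_\mu=n$.
Every scalar product on $\kgot$ satisfies \eqref{eq:norm}. We rescale it so
that the closed ball of radius $\ell n$ in $\kgot^*$ lies in the original open
ball of radius $\sqrt r$. Theorem \ref{theo:precise} then applies.
\end{proof}

\section{Example: the cotangent bundle of a circle}\label{sec:example}

Let the circle act by rotations on $M=\R\times S^1$, with coordinates
$(x,\theta)$. For $k>0$ we take the moment map $kx$ and the compatible metric
$$
g=k\big(\phi(x)^{-1}dx^2+\phi(x)\,d\theta^2\big),\qquad\phi>0 .
$$
Its curvature is $-\phi''/2k$. It is complete if and only if
$\int\phi^{-1/2}dx$ diverges at both ends. Each reduced space is a point and
the action is free, so both formal quantizations are equal to $L^2(S^1)$.

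In the conformal coordinate $\int dx/\phi$, the Dirac equation separates. Put
$$
I_m(x)=\int_0^x\frac{ky-m}{\phi(y)}\,dy .
$$
With the half-form correction, the even and odd solutions of weight $m$ satisfy,
up to a constant factor,
$$
|s^\pm|^2=\phi^{-1/2}e^{\mp2I_m}.
$$

\subsection{The curvature bound is needed}
Take $\phi=(2+x^2)\log^2(2+x^2)$. The metric is complete, and its curvature is
of order $-\log^2|x|$ at infinity. Each $I_m$ is bounded, so neither $s^+$ nor
$s^-$ is square-integrable. Thus $\Hcal(M,S)=0$ for every $k$. Completeness and
properness alone do not give the conclusion of Theorem \ref{theo:main}, even
for large $k$.

\subsection{A threshold is needed in Theorem \ref{theo:RR}}
Take $\phi=1+x^2$, so that the curvature is $-1/k$. Without the half-form
correction, the holomorphic section of weight $m$ has squared norm $e^{-2I_m}$,
which is comparable to $(1+x^2)^{-k}$. The even part of the $L^2$-kernel is
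therefore $L^2(S^1)$ if $k>\frac12$, and it is zero if $k\le\frac12$.

\end{document}
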